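\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}

\title{The Perfect--Mirsky conjecture for doubly stochastic matrices of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies which complex numbers are eigenvalues of doubly stochastic
matrices of order $n$. Perfect and Mirsky conjectured in 1965 that these numbers
fill the union of the regular polygons spanned by the $k$-th roots of unity,
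$k\le n$. The conjecture is known to hold for $n\le 4$ and to fail for $n=5$.
We prove that it holds for every sufficiently large $n$, and we identify the
matrices that attain the edges of the region. Eigenvectors with uniform moduli are
treated first, and the non-uniform case is then reduced to this one. An exact
criterion for consensus in balanced networks with delay follows.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Doubly stochastic matrices describe the averaging rules that preserve the mean.
They appear as Markov chains with uniform stationary law, in the theory of
majorization, and as average consensus protocols on balanced networks
\cite{OSM}. Their eigenvalues close to the unit circle correspond to slowly damped
oscillations, so it is natural to ask where these eigenvalues can lie. Let $\DD_n$
be the set of all eigenvalues of all doubly stochastic matrices of order $n$. Let
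$\Pi_k$ be the convex hull of the $k$-th roots of unity, and put
\[
\PP_n=\Pi_1\cup\Pi_2\cup\dots\cup\Pi_n .
\]

For matrices that are only stochastic, the question goes back to Kolmogorov. It
was answered by Karpelevich \cite{Kar}, after work of Dmitriev and Dynkin
\cite{DD}. For doubly stochastic matrices, Perfect and Mirsky \cite{PM} showed that
$\PP_n\subset\DD_n$, conjectured that equality holds, and proved it for $n\le3$.
Mashreghi and Rivard \cite{MR} found a counterexample of order $5$, and Levick,
Pereira and Kribs \cite{LPK} proved equality for $n=4$. A different description of
$\DD_n$, proposed in \cite{LPK}, was refuted in \cite{KK}. The computations of
Harlev, Johnson and Lim \cite{HJL} produced no counterexample to the original
conjecture for $6\le n\le 11$. To our knowledge, $\DD_n$ has not been determined
for any $n\ge5$. The general outer bounds known to us are the Karpelevich region
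and the convex hull of $\PP_n$.

Here we prove that $\DD_n=\PP_n$ for \emph{all sufficiently large} $n$, so that
the conjecture has only finitely many exceptions. We also show that a boundary
eigenvalue inside the unit disc forces the matrix to have a circulant block with
two nonzero diagonals. The proof uses no computer calculation. The threshold $n_0$
that it gives is effective but very large, and the orders $6\le n<n_0$ are not
decided.

The method comes from the analysis of delayed consensus by Bliman and
Ferrari-Trecate \cite[Section 5]{BFT}. They split a Laplacian into semidefinite
pieces, one for each delay, and test the characteristic equation against a critical
eigenfunction. The result is a scalar relation between phase factors with
nonnegative coefficients, from which non-uniform delays are seen to be no worse than
uniform ones. In our setting the pieces are permutations, and the phase lags are
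the increments of the argument of the eigenvector $v$. Testing against $v$ itself
gives only the convex hull of $\PP_n$. We instead divide the $i$-th equation by
$v_i$ and sum over the outermost entries of $v$. Summing eigenvector phases around
cycles and applying convexity is an idea of \cite{DD}; recent uses of it are found
in \cite{KOI,VG}. The new step is the proof that the outermost entries of a critical
eigenvector form an invariant set of constant modulus.

Section~\ref{sec:tools} collects the standard facts that we use.
Section~\ref{sec:critical} introduces critical eigenvalues. The main results are in
Sections~\ref{sec:uniform} and~\ref{sec:nonuniform}, and they are applied to
consensus in Section~\ref{sec:consensus}. Section~\ref{sec:examples} compares them
with the earlier bounds.

\section{Tools for doubly stochastic matrices}
\label{sec:tools}

A matrix $P\in\Rset^{n\times n}$ is \emph{doubly stochastic} if its entries are
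nonnegative and every row and column sums to $1$. By Birkhoff's theorem \cite{Bir},
$P$ is a convex combination of permutation matrices. We fix such a combination,
with positive weights, and regard it as a random permutation $\sigma$ of
$\{1,\dots,n\}$. Thus
\[
(Pf)_i=\Ex f_{\sigma i}
\]
for every vector $f$. The words ``every $\sigma$'' refer to the permutations in this
combination. A set $K$ is \emph{invariant} if $\sigma K=K$ for every $\sigma$.

For $f\in\Rset^n$ one has $\sum_i (Pf-f)_i=0$ and
\begin{equation}
\label{eq:energy}
\EE(f):=\sum_{i,j}P_{ij}(f_j-f_i)^2=2\sum_i f_i\,(f-Pf)_i .
\end{equation}
We write $\|f\|_1=\sum_i|f_i|$.

Let $C_k$ be the cyclic shift $(C_kf)_j=f_{j+1}$, $j\in\Zset/k\Zset$. The matrix
$\sum_a c_aC_k^a$ has the eigenvalue $\sum_a c_ae^{2\pi\ii a/k}$. Taking convex
combinations and adding an identity block gives $\PP_n\subset\DD_n$.

If $Pv=\lambda v$, then
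$\Ex\sum_i|v_{\sigma i}-\lambda v_i|^2=(1-|\lambda|^2)\sum_i|v_i|^2$. Hence
$|\lambda|\le1$. An eigenvalue of modulus $1$ is an eigenvalue of a permutation
matrix, and so it belongs to $\PP_n$.

Let $m\ge3$ and $\beta=\pi/m$. The outer normals of the edges of $\Pi_m$ have as
arguments the odd multiples of $\beta$. If $\alpha$ is such a multiple and
$|\theta-\alpha|\le\beta$, then for $\rho\ge0$
\begin{equation}
\label{eq:edge}
\rho e^{\ii\theta}\notin\operatorname{int}\Pi_m
\quad\Longleftrightarrow\quad
\rho\cos(\theta-\alpha)\ge\cos\beta .
\end{equation}

Finally, let $(M_l)_{0\le l\le T}$ be a square integrable martingale, real or
complex. By Doob's inequality, and by Markov's inequality together with the
orthogonality of the increments, each of the two events
\begin{equation}
\label{eq:doob}
\max_{l\le T}|M_l-M_0|>\xi,\qquad \sum_{l<T}|M_{l+1}-M_l|^2>\xi^2
\end{equation}
has probability at most $\xi^{-2}\,\Ex|M_T-M_0|^2$.

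\section{Critical eigenvalues and the outer ring}
\label{sec:critical}

\begin{definition}
An eigenvalue $\lambda$ of a doubly stochastic matrix $P$ of order $n$ is
\emph{critical} if $|\lambda|<1$ and $\lambda$ is not interior to any $\Pi_k$,
$3\le k\le n$.
\end{definition}

Every point of $\DD_n\setminus\PP_n$ is critical. Until the end of
Section~\ref{sec:nonuniform}, we assume that $n\ge2000$, that $\lambda$ is critical
and that $Pv=\lambda v$ with $v\ne0$. We write
\[
\lambda=\rho e^{\ii\theta},\qquad \delta=1-\rho>0,\qquad r_i=|v_i| .
\]
After scaling and renumbering, $1=r_1\ge r_2\ge\dots\ge r_n$, and we put
$r_{n+1}=0$. The triangle inequality gives $Pr\ge\rho r$ entrywise. Therefore
\begin{equation}
\label{eq:radial}
(r-Pr)_i\le\delta,\qquad \EE(r)\le2n\delta,\qquad \|Pr-r\|_1\le2n\delta .
\end{equation}

The first lemma says that $\lambda$ is close to the unit circle, and that its
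argument stays away from those of the roots of unity.

\begin{lemma}
\label{le:dioph}
One has $\delta\le5/n^2$. Moreover $|\theta-2\pi a/b|\ge n\delta/7$ for all integers
$a$ and $b$ with $1\le b\le n$.
\end{lemma}

\begin{proof}
Formula \eqref{eq:edge} with $m=n$ gives $\rho\ge\cos(\pi/n)$, whence the first
claim. Now take $m=b\lfloor n/b\rfloor$, so that $n/2<m\le n$, and let
$\beta=\pi/m$. Let $d\in[0,\beta]$ be the distance from $\theta$ to $2\beta\Zset$.
Then $d\le|\theta-2\pi a/b|$, and \eqref{eq:edge} reads
$\rho\cos(\beta-d)\ge\cos\beta$. Hence
\[
\delta\cos(\beta-d)\le\cos(\beta-d)-\cos\beta\le d\sin\beta ,
\]
and $\delta\le d\tan\beta\le7d/n$.
\end{proof}

The next lemma shows that a function with small energy and small drift cannot take
many well separated values. It will be applied twice, at different scales $h$.

\begin{lemma}
\label{le:cluster}
For every $\varepsilon\in(0,1)$ there is $n_1(\varepsilon)$ such that the following
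holds when $n\ge n_1(\varepsilon)$. Let $f\in\Rset^n$ and $h>0$ satisfy
\[
\EE(f)\le n^3\delta h^2/\varepsilon,\qquad \|Pf-f\|_1\le n^2\delta h/\varepsilon .
\]
Let $B\subset\{i:r_i\ge1/2\}$ be such that $|f_i-f_j|\ge h$ for distinct
$i,j\in B$. Then $|B|\le\varepsilon n$.
\end{lemma}

\begin{proof}
Assume that $|B|>\varepsilon n$. All asymptotic statements in this proof refer to
$n\to\infty$ with $\varepsilon$ fixed. Put
\[
L=\frac{10}{\varepsilon},\qquad
T=\Big\lceil\frac{1}{n^{3/2}\delta}\Big\rceil,\qquad
\xi=Ln^{-3/4},\qquad N=\frac{6Ln^{1/4}}{\varepsilon}.
\]
By Lemma~\ref{le:dioph}, $T\ge\sqrt n/5$ and $n^{-3/2}\le T\delta\le2n^{-3/2}$. Let
$X_0,\dots,X_T$ be the Markov chain with matrix $P$ and uniform initial law. It is
stationary.

The sequence $M_l=\lambda^{-l}v_{X_l}$ is a martingale, and
\[
\Ex|M_T-M_0|^2=(\rho^{-2T}-1)\,\frac1n\sum_ir_i^2\le3T\delta\le6n^{-3/2}.
\]
So the two events \eqref{eq:doob} have total probability at most $12/L^2$.

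Next, $f_{X_l}-f_{X_0}$ is the sum of a martingale and of the drift
$\sum_{l'<l}(Pf-f)_{X_{l'}}$. The second moment of this martingale at time $T$ is at
most $T\EE(f)/n\le2\sqrt n\,h^2/\varepsilon$. The expected maximum of the modulus of
the drift is at most $T\|Pf-f\|_1/n\le2h/(\varepsilon\sqrt n)$. Consequently the
event
\begin{equation}
\label{eq:wander}
\max_{l\le T}|f_{X_l}-f_{X_0}|>Ln^{1/4}h
\end{equation}
has probability at most $8/(\varepsilon L^2)+o(1)$. For large $n$, the three events
in \eqref{eq:doob} and \eqref{eq:wander} have total probability less than
$\varepsilon/2$.

For $i\in B$ let $W_i=\{j:|f_j-f_i|\le Ln^{1/4}h\}$. Each index $j$ lies in at most
$3Ln^{1/4}$ of these sets. Hence at most $\varepsilon n/2$ of them have more than $N$
elements. So, with probability greater than $\varepsilon/2$, we have $X_0\in B$ and
$|W_{X_0}|\le N$. We can therefore fix a trajectory that starts in $B$, visits at
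most $N$ states, and avoids both events \eqref{eq:doob}.

Along this trajectory $|M_0|\ge1/2$ and $|M_l-M_0|\le\xi$. Let $\eta_l$ be the
principal argument of $M_{l+1}/M_l$. Then
\begin{equation}
\label{eq:eta}
\Big|\sum_{l<T}\eta_l\Big|\le3\xi,\qquad \sum_{l<T}\eta_l^2\le9\xi^2 ,
\end{equation}
and the argument of $v_{X_l}$ increases by $\theta+\eta_l$, modulo $2\pi$, at
step $l$.

Follow the trajectory and erase a cycle each time a state is repeated. This divides
the $T$ steps into simple cycles and one simple path, each with at most $N$ steps.
On a cycle with $b$ steps the increments $\theta+\eta_l$ add up to a multiple of
$2\pi$. So the mean of $\eta_l$ over the cycle equals $2\pi a/b-\theta$ for some
integer $a$, and by \eqref{eq:eta} its modulus is at most $3\xi$. Two different
numbers of this form differ by at least $2\pi/N^2$. This is of order $n^{-1/2}$ and
exceeds $6\xi$ for large $n$. Thus all cycles have the same mean $\kappa$, and
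$|\kappa|\ge n\delta/7$ by Lemma~\ref{le:dioph}.

The cycles contain at least $T-N\ge T/2$ steps. By the Cauchy--Schwarz inequality,
the path contributes at most $3\xi\sqrt N$ to $|\sum\eta_l|$. Now \eqref{eq:eta}
yields
\[
\frac{n^{-1/2}}{14}\le\frac{|\kappa|\,T}{2}\le3\xi\,(1+\sqrt N)=O(n^{-5/8}),
\]
which is false for large $n$.
\end{proof}

As a first consequence, the largest entries of $v$ lie in a thin ring that is
separated from the other entries by a gap.

\begin{lemma}
\label{le:ring}
Let $\Gamma=10^4$ and $0<\varepsilon\le1/10$. If $n$ is large enough in terms of
$\varepsilon$, there is $k\in\{1,\dots,n\}$ such that
\[
r_k\ge1-\varepsilon,\qquad r_k-r_{k+1}\ge\Gamma/n .
\]
\end{lemma}

\begin{proof}
Let $h=\Gamma/n$. If there is no such $k$, every closed subinterval of
$[1-\varepsilon,1]$ of length $h$ contains some $r_i$. Choosing one in every second
interval gives at least $\varepsilon n/(3\Gamma)$ values $r_i\ge1/2$ at mutual
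distances at least $h$. By \eqref{eq:radial}, this contradicts
Lemma~\ref{le:cluster} applied to $f=r$ with $\varepsilon/(4\Gamma)$ in place of
$\varepsilon$.
\end{proof}

\section{The case of uniform moduli}
\label{sec:uniform}

We first describe the test. Let $K$ be a set of $k\ge1$ indices on which $v$ does
not vanish. Put
\[
m=k\lfloor n/k\rfloor\in(n/2,n],\qquad \beta=\pi/m,
\]
and let $\alpha$ be an odd multiple of $\beta$ with $|\theta-\alpha|\le\beta$. For
each $\sigma$ and each $i\in K$, define $a_i\ge-1$ and $y_i\in(-\pi,\pi]$ by
\[
v_{\sigma i}/v_i=(1+a_i)\,e^{\ii(\alpha+y_i)},
\]
with $y_i=0$ if $v_{\sigma i}=0$. Dividing the $i$-th eigenvalue equation by $v_i$
gives
\begin{equation}
\label{eq:row}
\Ex\,(1+a_i)\,e^{\ii y_i}=\rho\,e^{\ii(\theta-\alpha)},\qquad i\in K .
\end{equation}
We sum the real parts over $K$. With
\[
\Phi(\sigma)=\sum_{i\in K}\big((1+a_i)\cos y_i-\cos\beta\big),
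\]
formula \eqref{eq:edge} gives
\begin{equation}
\label{eq:test}
\Ex\Phi=k\big(\rho\cos(\theta-\alpha)-\cos\beta\big)\ge0 .
\end{equation}

If $J\subset K$ and $\sigma J=J$, the product of the ratios $v_{\sigma i}/v_i$ over
$J$ is $1$. Hence
\begin{equation}
\label{eq:winding}
|J|\,\alpha+\sum_{i\in J}y_i\in2\pi\Zset .
\end{equation}
Note that $k\alpha$ is an odd multiple of $k\beta$, while $2\pi=2(m/k)\,k\beta$ is an
even multiple. So if $\sigma K=K$, the sum $\sum_{i\in K}y_i$ is an odd multiple of
$k\beta$. In that case let $s=s(\sigma)\in\{-1,1\}$ be its sign. If $\sigma K\ne K$,
let $s=-1$. Define
\[
z_i=y_i-s\beta,\qquad Z=\sum_{i\in K}z_i,\qquad Q=\sum_{i\in K}z_i^2 .
\]
By construction,
\begin{equation}
\label{eq:sign}
sZ\ge0\quad\text{whenever }\sigma K=K .
\end{equation}
Since $|z_i|\le\pi+\beta\le3.16$, we have $z_i^2\le10$, $1-\cos z_i\ge z_i^2/5$ and
$|z_i-\sin z_i|\le z_i^2$. Therefore
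\begin{equation}
\label{eq:cos}
\cos\beta-\cos y_i=(1-\cos z_i)\cos\beta+s\sin z_i\sin\beta
\ \ge\ s z_i\sin\beta+\frac{z_i^2}{7}.
\end{equation}

\begin{theorem}[Uniform moduli]
\label{th:uniform}
Assume that $|v_i|$ is constant and nonzero on a nonempty invariant set $K$. Then
$k=|K|>n/2$. After a renumbering of the indices,
\begin{equation}
\label{eq:block}
\begin{gathered}
P=\big((1-t)C_k^a+tC_k^{a+1}\big)\oplus P',\\
\lambda=(1-t)e^{2\pi\ii a/k}+te^{2\pi\ii(a+1)/k},
\end{gathered}
\end{equation}
where $a$ is an integer, $0<t<1$, and $P'$ is doubly stochastic or empty. In
particular $\lambda\in\Pi_k$.
\end{theorem}

\begin{proof}
Here all $a_i$ vanish, so \eqref{eq:sign} and \eqref{eq:cos} give $\Phi\le-Q/7$. By
\eqref{eq:test}, $Q=0$ for every $\sigma$. This means that
$v_{\sigma i}=e^{\ii(\alpha+s\beta)}v_i$ for all $i\in K$. Both signs $s$ occur,
since $|\lambda|<1$. The set $\{v_i:i\in K\}$ is therefore invariant under
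multiplication by $\omega=e^{2\ii\beta}$, and it has at least $m$ elements. As
$k\le m$, we get $k=m$, and $K$ can be numbered by $\Zset/k\Zset$ so that
$v_j=\omega^jv_0$. Write $e^{\ii(\alpha-\beta)}=\omega^a$. Every $\sigma$ then acts
on $K$ as $j\mapsto j+a$ or as $j\mapsto j+a+1$. This is \eqref{eq:block} with
$t=\Pb(s=1)$.
\end{proof}

\section{The case of non-uniform moduli}
\label{sec:nonuniform}

We now remove the assumption on the moduli. For large $n$, the conclusion is the
same as in Section~\ref{sec:uniform}.

\begin{theorem}[Arbitrary moduli]
\label{th:main}
There is an absolute constant $n_0$ such that, for all $n\ge n_0$,
\[
\DD_n=\Pi_1\cup\Pi_2\cup\dots\cup\Pi_n .
\]
Moreover, if $\lambda$ is a critical eigenvalue of a doubly stochastic matrix $P$ of
order $n\ge n_0$, then $P$ and $\lambda$ have the form \eqref{eq:block} with
$n/2<k\le n$.
\end{theorem}

The theorem will follow from four lemmas. The notation $X\lesssim Y$ means
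$X\le CY$ with an absolute constant $C$. We take $\varepsilon\le1/10$ smaller than
a suitable absolute constant, and then $n$ large in terms of $\varepsilon$. The
implied constants do not depend on $\varepsilon$.

Let $k$ be given by Lemma~\ref{le:ring}, and apply the definitions of
Section~\ref{sec:uniform} to $K=\{1,\dots,k\}$. Put
\[
f_i=\max(r_i,r_k),\qquad \EE=\EE(f),\qquad u=Pf-f .
\]
For $1\le j<k$ put
\[
K_j=\{1,\dots,j\},\qquad g_j=r_j-r_{j+1},\qquad
I_j=-\sum_{i\in K_j}u_i=\Ex\sum_{i\in K_j}(f_i-f_{\sigma i}).
\]
For each $\sigma$, the last sum is at least $g_j\,|K_j\setminus\sigma K_j|$. Together
with $Pf\ge Pr$ and \eqref{eq:radial}, this gives
\begin{equation}
\label{eq:level}
g_j\,\Pb(\sigma K_j\ne K_j)\le I_j\le j\delta .
\end{equation}
We have $f=r_k+\sum_{j<k}g_j\mathbf 1_{K_j}$ and $\sum_{j<k}g_j\le\varepsilon$. So
\eqref{eq:energy} yields
\begin{equation}
\label{eq:layers}
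\EE=2\sum_{j<k}g_jI_j\le2\varepsilon k\delta .
\end{equation}
Our aim is to show that $\EE=0$.

For each $\sigma$ define
\[
R=\sum_{i=1}^n(f_{\sigma i}-f_i)^2,\qquad
\Lambda=\sum_{i\in K}(f_{\sigma i}-r_{\sigma i})+\sum_{i\notin K}(f_{\sigma i}-r_k).
\]
Then $\Ex R=\EE$, and all the terms of $\Lambda$ are nonnegative. By
Lemma~\ref{le:ring},
\begin{equation}
\label{eq:leak}
\Lambda\ge\Gamma/n\quad\text{whenever }\sigma K\ne K .
\end{equation}
Since $r_i\ge0.9$ on $K$, we also have
\begin{equation}
\label{eq:abound}
|a_i|\le2|f_{\sigma i}-f_i|+2(f_{\sigma i}-r_{\sigma i}),\qquad i\in K .
\end{equation}

The first lemma bounds the non-uniformity of the phases, and the exchange between
$K$ and its complement, by the energy of the moduli.

\begin{lemma}
\label{le:slack}
For every $\sigma$,
\[
\Phi\le5R-\tfrac1{120}\big(Q+\Lambda+\beta|Z|\big).
\]
Consequently $\Ex(Q+\Lambda+\beta|Z|)\le600\,\EE$.
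\end{lemma}

\begin{proof}
Write $\Phi=\cos\beta\sum a_i-\sum(1+a_i)(\cos\beta-\cos y_i)$, with sums over $K$.
By \eqref{eq:cos},
\begin{equation}
\label{eq:phi}
\Phi\le\cos\beta\sum a_i-sZ\sin\beta+\beta\sum|a_iz_i|-\frac17\sum(1+a_i)z_i^2 .
\end{equation}
We estimate the three sums. First,
\[
\sum_{i\in K}a_i=\sum_{i=1}^n\Big(\frac{f_{\sigma i}}{f_i}-1\Big)
-\sum_{i\in K}\frac{f_{\sigma i}-r_{\sigma i}}{r_i}
-\sum_{i\notin K}\frac{f_{\sigma i}-r_k}{r_k}\le4R-\Lambda .
\]
Here we used $x-1\le\log x+(x-1)^2$ for $x\ge1/2$, and
$\sum_{i=1}^n\log(f_{\sigma i}/f_i)=0$. Second, \eqref{eq:abound} gives
$\sum|a_iz_i|\le R+Q+7\Lambda$. Third, if $a_i<-1/2$, then $r_{\sigma i}<1/2$. In
that case $f_{\sigma i}-r_{\sigma i}\ge0.4$, so
$z_i^2\le25(f_{\sigma i}-r_{\sigma i})$. Hence $Q\le2\sum(1+a_i)z_i^2+25\Lambda$, and
\[
\frac17\sum(1+a_i)z_i^2\ge\frac{Q}{50}-\frac{\Lambda}{2}.
\]
Since $\beta\le1/300$, substitution in \eqref{eq:phi} gives
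\begin{equation}
\label{eq:phi2}
\Phi\le5R-sZ\sin\beta-\frac{Q}{60}-0.4\,\Lambda .
\end{equation}

If $\sigma K=K$, then $sZ=|Z|$ by \eqref{eq:sign}, and the claim follows. If
$\sigma K\ne K$, we use $-sZ\sin\beta\le-|Z|\sin\beta+2\beta|Z|$. From
$k\beta^2\le20/n$ and \eqref{eq:leak},
\[
2\beta|Z|\le2\beta\sqrt{kQ}\le\frac{Q}{120}+120k\beta^2\le\frac{Q}{120}+0.24\,\Lambda ,
\]
and the claim follows again from \eqref{eq:phi2}. The last assertion is a
consequence of \eqref{eq:test}.
\end{proof}

Replacing $\lambda$ and $v$ by their conjugates if necessary, we may assume that
$\theta-\alpha=d-\beta$ with $0\le d\le\beta$. Put
\[
p=\Pb(s=1),\qquad
\gamma=\begin{cases}-d&\text{if }s=-1,\\ 2\beta-d&\text{if }s=1,\end{cases}
\qquad \eta_i=\gamma+z_i .
\]
Then \eqref{eq:row} becomes
\begin{equation}
\label{eq:row2}
\Ex\,(1+a_i)\,e^{\ii\eta_i}=\rho,\qquad i\in K .
\end{equation}
The imaginary part of this relation determines $p$ up to a small relative error.

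\begin{lemma}
\label{le:p}
One has $\delta/(9\beta^2)\le p\le2/3$ and $\Ex\gamma^2\lesssim\delta$.
\end{lemma}

\begin{proof}
The number $\theta-d$ is a multiple of $2\pi/m$. So $d\ge n\delta/7$ by
Lemma~\ref{le:dioph}, and $\beta d\ge\delta/3$. By Lemma~\ref{le:slack} and
\eqref{eq:layers}, $\Ex\Phi\le5\EE\le k\delta$. Then \eqref{eq:test} gives
\[
\beta d/3\le2\sin(\beta-d/2)\sin(d/2)=\cos(\beta-d)-\cos\beta\le2\delta .
\]
Thus
\begin{equation}
\label{eq:bd}
\delta/3\le\beta d\le6\delta .
\end{equation}

By \eqref{eq:row2}, $\Ex\sum(1+a_i)\sin\eta_i=0$, the sum being over $K$. Using
\eqref{eq:abound}, we get
\[
\Big|\Ex\sum\eta_i\Big|\le\Ex\sum\big(\eta_i^2+|a_i\eta_i|\big)
\lesssim k\,\Ex\gamma^2+\Ex(Q+R+\Lambda).
\]
Now $\Ex\sum\eta_i=k(2\beta p-d)+\Ex Z$ and $\Ex\gamma^2\le d^2+4\beta^2p$. By
Lemma~\ref{le:slack}, \eqref{eq:layers} and \eqref{eq:bd},
\[
|2\beta p-d|\lesssim\frac{\varepsilon\delta}{\beta}+d^2+\beta^2p
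\lesssim(\varepsilon+\beta)\,d+\beta^2p .
\]
For small $\varepsilon$ and large $n$ it follows that
$d/(3\beta)\le p\le2d/(3\beta)$. Both claims now result from \eqref{eq:bd} and
$d\le\beta$.
\end{proof}

The real part of \eqref{eq:row2} controls the drift $u$.

\begin{lemma}
\label{le:drift}
One has $\|u\|_1\lesssim\sqrt{n\delta\,\EE}$.
\end{lemma}

\begin{proof}
By \eqref{eq:row2}, $\Ex\,r_{\sigma i}\cos\eta_i=\rho r_i$ for $i\in K$. Therefore
\begin{equation}
\label{eq:u}
u_i=\begin{cases}
\Ex\,r_{\sigma i}(1-\cos\eta_i)-\delta r_i+\Ex(f_{\sigma i}-r_{\sigma i}),&i\in K,\\
\Ex(f_{\sigma i}-r_k),&i\notin K .
\end{cases}
\end{equation}
Let $c=\Ex(1-\cos\gamma)-\delta$. Write $u_i=cr_i+e_i$ for $i\in K$, and $u_i=e_i$
otherwise. For $i\in K$,
\[
e_i=\Ex\big[(r_{\sigma i}-r_i)(1-\cos\gamma)+r_{\sigma i}(\cos\gamma-\cos\eta_i)
+(f_{\sigma i}-r_{\sigma i})\big].
\]
We have $1-\cos\gamma\le|\gamma|\le1$ and
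$|\cos\gamma-\cos\eta_i|\le|\gamma||z_i|+z_i^2$. Hence
\begin{align*}
\|e\|_1&\lesssim\Ex(Q+\Lambda)
+\Ex\Big[|\gamma|\sum_{i\in K}\big(|f_{\sigma i}-f_i|+|z_i|\big)\Big]\\
&\lesssim\Ex(Q+\Lambda)+\sqrt{k\,\Ex\gamma^2\;\Ex(R+Q)} .
\end{align*}
By Lemmas~\ref{le:slack} and~\ref{le:p}, and since $\EE\le n\delta$, this gives
$\|e\|_1\lesssim\sqrt{n\delta\,\EE}$. Finally $\sum_iu_i=0$, so
$|c|\sum_{i\in K}r_i\le\|e\|_1$ and $\|u\|_1\le2\|e\|_1$.
\end{proof}

The last lemma shows that each term $g_jI_j$ in \eqref{eq:layers} has a small
factor.

\begin{lemma}
\label{le:alternative}
For each $j<k$, at least one of the following holds:
\[
\text{\rm(a)}\quad g_j\lesssim\frac{\|u\|_1}{n^2\delta},\qquad\qquad
\text{\rm(b)}\quad I_j\lesssim\EE .
\]
\end{lemma}

\begin{proof}
If $\Pb(\sigma K_j\ne K_j)\ge p/10$, then \eqref{eq:level} gives
$g_j\le10\|u\|_1/p$. As $\beta\le2\pi/n$, Lemma~\ref{le:p} yields (a).

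Assume now that $\Pb(\sigma K_j\ne K_j)<p/10$. By \eqref{eq:leak},
Lemma~\ref{le:slack} and \eqref{eq:layers},
\[
\Pb(\sigma K\ne K)\le n\,\Ex\Lambda/\Gamma\lesssim\varepsilon n^2\delta\lesssim\varepsilon ,
\]
so we may assume that this probability is at most $1/12$. Consider the permutations
that preserve both $K$ and $K_j$. Those with $s=1$ have probability at least $9p/10$.
Those with $s=-1$ have probability at least $\frac13-\frac1{12}-\frac1{15}$, which
exceeds $p/10$. So there are two such permutations $\sigma^+$ and $\sigma^-$, with
signs $+1$ and $-1$, for which $Q\le10\,\Ex Q/p$.

Let $J$ be the smaller of the sets $K_j$ and $K\setminus K_j$. Then
$0<2\beta|J|\le\pi$. Both permutations preserve $J$, and subtracting their relations
\eqref{eq:winding} gives
\[
2\beta|J|+\sum_{i\in J}\big(z_i(\sigma^+)-z_i(\sigma^-)\big)\in2\pi\Zset .
\]
The distance from $2\beta|J|$ to $2\pi\Zset$ is $2\beta|J|$. Hence
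$2\beta|J|\le2\sqrt{10\,|J|\,\Ex Q/p}$. By Lemmas~\ref{le:p} and~\ref{le:slack},
\begin{equation}
\label{eq:J}
|J|\,\delta\le9\,|J|\,\beta^2p\le90\,\Ex Q\lesssim\EE .
\end{equation}
If $J=K_j$, then (b) follows from \eqref{eq:level} and \eqref{eq:J}. If
$J=K\setminus K_j$, we use \eqref{eq:u} and $1-\cos\eta_i\le\gamma^2+z_i^2$ to get
\[
I_j=\sum_{i\notin K_j}u_i\le|J|\,\Ex\gamma^2+\Ex Q+\Ex\Lambda .
\]
Then (b) follows from Lemmas~\ref{le:slack} and~\ref{le:p} and from \eqref{eq:J}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\lambda$ be critical, and assume that $\EE>0$. Define $H>0$ by
\[
\EE=n^3\delta H^2 .
\]
Lemma~\ref{le:drift} reads $\|u\|_1\lesssim n^2\delta H$. Hence $g_j\lesssim H$ for
the indices $j$ that satisfy (a).

Put $h=\varepsilon H$. Then $\EE=n^3\delta h^2/\varepsilon^2$, and
$\|u\|_1\le n^2\delta h/\varepsilon^2$ if $\varepsilon$ is small. On the set
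$B=\{j<k:g_j\ge h\}$ we have $r_j\ge1/2$, and the values of $f$ are at mutual
distances at least $h$. Lemma~\ref{le:cluster}, with $\varepsilon^2$ in place of
$\varepsilon$, gives $|B|\le\varepsilon^2n$. Therefore
\[
\sum_{j\text{ satisfying (a)}}g_j\lesssim nh+|B|\,H\lesssim\varepsilon nH .
\]
For these indices we use $I_j\le\|u\|_1$. For the others we use (b) and
$\sum_{j<k}g_j\le\varepsilon$. The identity in \eqref{eq:layers} then gives
\[
\EE\lesssim\varepsilon nH\cdot n^2\delta H+\varepsilon\,\EE=2\varepsilon\,\EE .
\]
The implied constant is absolute, so this is impossible for small $\varepsilon$. We
fix such an $\varepsilon$, and then take $n_0$ so large that all the preceding
lemmas apply.

Thus $\EE=0$. For every $\sigma$ we then have $R=0$, and also $\Lambda=0$ by
Lemma~\ref{le:slack}. By \eqref{eq:leak}, $K$ is invariant, and $r_{\sigma i}=r_i$
for $i\in K$. So the set $\{i:r_i=1\}$ is invariant, and Theorem~\ref{th:uniform}
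applies to it. This proves \eqref{eq:block} and shows that $\lambda\in\PP_n$. Since
every point of $\DD_n\setminus\PP_n$ would be critical, $\DD_n=\PP_n$.
\end{proof}

Table~\ref{ta:status} shows the resulting state of the conjecture.

\begin{table}[h]
\centering
\begin{tabular}{c||c|c|}
Order & $\DD_n=\PP_n$ & Source\\
\hline
$n\le3$ & true & \cite{PM}\\
$n=4$ & true & \cite{LPK}\\
$n=5$ & false & \cite{MR}\\
$6\le n<n_0$ & undecided & numerical support for $n\le11$ in \cite{HJL}\\
$n\ge n_0$ & true & Theorem~\ref{th:main}\\
\hline
\end{tabular}
\caption{The Perfect--Mirsky conjecture according to the order.}
\label{ta:status}
\end{table}

\begin{remark}
No compactness argument has been used, so $n_0$ can be computed from the proof. We
have not optimized it. By \cite{MR}, no value smaller than $6$ is admissible.
\end{remark}

\section{A network-independent condition for consensus}
\label{sec:consensus}

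Consider identical linear agents that exchange their states with a delay
$\tau\ge0$:
\begin{equation}
\label{eq:agents}
\dot x_i(t)=Fx_i(t)+G\sum_{j\ne i}w_{ij}\big(x_j(t-\tau)-x_i(t-\tau)\big).
\end{equation}
Here $F$ and $G$ are square matrices, and $w_{ij}\ge0$. Call the network
\emph{admissible} if it is strongly connected and
$\sum_{j\ne i}w_{ij}=\sum_{j\ne i}w_{ji}\le1$ for each $i$. Consensus means that the
deviations of the $x_i$ from their average obey an exponentially stable equation.

\begin{corollary}
Let $n\ge n_0$. System \eqref{eq:agents} reaches consensus on every admissible
network with at most $n$ agents \emph{if and only if}
\[
\det\big(\zeta I-F-(\lambda-1)e^{-\zeta\tau}G\big)\ne0
\]
for all $\lambda\in\PP_n\setminus\{1\}$ and all complex $\zeta$ with
$\operatorname{Re}\zeta\ge0$.
\end{corollary}

\begin{proof}
Admissible weights are the off-diagonal entries of irreducible doubly stochastic
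matrices $P$. For such a matrix, $1$ is a simple eigenvalue. Triangularize $P$ on
the vectors with zero average. The characteristic function of the deviations is then
the product of the above determinants over the eigenvalues $\lambda\ne1$ of $P$.
Exponential stability is equivalent to the absence of roots with
$\operatorname{Re}\zeta\ge0$ \cite{HVL}.

Adding an identity block to $P$ shows that these eigenvalues lie in $\DD_n=\PP_n$.
Conversely, each $\lambda\in\PP_n\setminus\{1\}$ is an eigenvalue of a doubly
stochastic matrix of order $n$. That matrix is a direct sum of irreducible doubly
stochastic blocks, and one of them has the eigenvalue $\lambda$.
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{A ring with two neighbors}

The matrix $(1-t)C_k^a+tC_k^{a+1}$ describes a ring in which each agent averages
two consecutive agents, always with the same weights. As $t$ goes from $0$ to $1$,
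the eigenvalue in \eqref{eq:block} runs along an edge of $\Pi_k$. A boundary point
of $\PP_n$ in the open unit disc is critical. So for $n\ge n_0$, a doubly stochastic
matrix of order $n$ can have such a point as an eigenvalue only if it contains one
of these rings as an isolated component.

\subsection{A ring with a shortcut}

This example shows the distance between Theorem~\ref{th:main} and the two earlier
bounds. Consider the Markov chain on $\{0,\dots,n-1\}$ that moves from $j$ to $j+1$
for $j<n-1$, and from $n-1$ to $0$ or $1$ with equal probabilities. Its eigenvalues
are the roots of $\lambda^n=(1+\lambda)/2$. One of them is $\lambda=e^w$, where $w$
is the small solution of
\[
(n-\tfrac12)\,w=2\pi\ii+\log\cosh(w/2).
\]
The contraction principle gives
\[
w=\frac{2\pi\ii}{n-1/2}-\frac{\pi^2}{2n^3}+O(n^{-4}).
\]
So $1-|\lambda|\sim\pi^2/(2n^3)$. The argument $\theta$ of $\lambda$ lies between
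$2\pi/n$ and $2\pi/(n-1)$, at distance $(\pi+o(1))/n^2$ from each.

The point $\lambda$ belongs to the Karpelevich region by construction. For large $n$
it also belongs to the convex hull of $\PP_n$, because the chord from
$e^{2\pi\ii/n}$ to $e^{2\pi\ii/(n-1)}$ stays within $O(n^{-4})$ of the unit circle.

On the other hand, the ray of argument $\theta$ leaves $\Pi_{n-1}$ and $\Pi_n$ at
distance $(1+o(1))\,\pi^2/n^3$ from the circle. For $3\le k\le n-1$ it leaves
$\Pi_k$ at radius $1/(\cos\theta+\sin\theta\tan(\pi/k))$, which increases with $k$.
By Theorem~\ref{th:main}, the smallest value of $1-|\mu|$ over the points
$\mu\in\DD_n$ on this ray is therefore $(1+o(1))\,\pi^2/n^3$. This is twice the
value for $\lambda$, which satisfies both earlier bounds.

\section{Conclusions}

We determined the eigenvalue region of the doubly stochastic matrices of every
sufficiently large order. It is the union of polygons conjectured by Perfect and
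Mirsky, and its edges are attained only by matrices with a circulant block. The
proof tests the eigenvalue equation on the outer ring of an eigenvector, one
permutation at a time, and shows that non-uniform moduli give no advantage. It
remains open whether $n=5$ is the only exception.

\begin{thebibliography}{99}

\bibitem{Bir} G. Birkhoff. Tres observaciones sobre el \'algebra lineal.
\emph{Univ. Nac. Tucum\'an Rev. Ser. A}, 5:147--151, 1946.

\bibitem{BFT} P.-A. Bliman and G. Ferrari-Trecate. Average consensus problems in
networks of agents with delayed communications. arXiv:math/0503009, 2005.

\bibitem{DD} N. A. Dmitriev and E. B. Dynkin. On characteristic roots of stochastic
matrices. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 10:167--184, 1946.

\bibitem{HVL} J. K. Hale and S. M. Verduyn Lunel. \emph{Introduction to Functional
Differential Equations}. Springer, 1993.

\bibitem{HJL} A. Harlev, C. R. Johnson, and D. Lim. The doubly stochastic single
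eigenvalue problem: a computational approach. \emph{Experimental Mathematics}, 31,
2022.

\bibitem{Kar} F. I. Karpelevich. On the characteristic roots of matrices with
nonnegative elements. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 15:361--383, 1951.

\bibitem{KK} B. Kim and J. Kim. Conjectures about determining the regions of
eigenvalues of stochastic and doubly stochastic matrices. \emph{Linear Algebra
Appl.}, 637, 2022.

\bibitem{KOI} A. Kolchinsky, N. Ohga, and S. Ito. Cycle affinity and winding
localize eigenvalues of Markov generators. arXiv:2605.15884, 2026.

\bibitem{LPK} J. Levick, R. Pereira, and D. W. Kribs. The four-dimensional
Perfect--Mirsky conjecture. \emph{Proc. Amer. Math. Soc.}, 143:1951--1956, 2015.

\bibitem{MR} J. Mashreghi and R. Rivard. On a conjecture about the eigenvalues of
doubly stochastic matrices. \emph{Linear Multilinear Algebra}, 55:491--498, 2007.

\bibitem{OSM} R. Olfati-Saber and R. M. Murray. Consensus problems in networks of
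agents with switching topology and time-delays. \emph{IEEE Trans. Automat. Control},
49:1520--1533, 2004.

\bibitem{PM} H. Perfect and L. Mirsky. Spectral properties of doubly-stochastic
matrices. \emph{Monatsh. Math.}, 69:35--57, 1965.

\bibitem{VG} B. F. Verbeken and V. Ginis. On the spectral region of $n$-cycle
stochastic matrices. arXiv:2606.10143, 2026.

\end{thebibliography}

\end{document}
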